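\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\title{Unique Continuation for Anisotropic Elastic Waves Starting from Rest, and the Recovery of a Seismic Rupture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of an unknown fault and its slip history from the elastic waves recorded on a small patch of the surface. The medium is known, smooth, heterogeneous and anisotropic. The obstacle to uniqueness is that anisotropic elasticity has double complex characteristics, which violate the hypotheses of the unique continuation theorems of Calder\'on and Tataru. We show that these can be avoided for waves that start from rest. We prove unique continuation from any open set under an explicit pointwise condition on the stiffness tensor. The condition fails only in codimension two, and the result covers an open and dense set of smooth media with all 21 moduli variable. It also covers transversely isotropic media with a variable axis, apart from explicit degeneracies. Where the condition holds, the continuation takes finite time and is logarithmically stable. As a consequence, one recording determines the fault and the slip, with no restriction on the rupture speed, the slip profile or the ray geometry.
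\end{abstract}

\section{Introduction}

Let $\rho\in C^\infty(\R^3)$ be positive and let $\bC$ be a smooth field of stiffness tensors on $\R^3$. By a stiffness tensor we mean a positive definite symmetric linear map on the space of symmetric $3\times3$ matrices. We write $e(u)$ for the symmetric gradient of $u$ and consider the elastic wave operator
\[
\LL u=\rho\,\p_t^2u-\dv(\bC e(u)).
\]
Let $\Omega\subset\R^3$ be a bounded convex domain with smooth boundary. A \emph{rupture} consists of a compact set $S\subset\Omega$ of measure zero, the fault, and a displacement $u\in L^2_{loc}(\R;H^1(\Omega\setminus S))$ that vanishes for $t<0$ and satisfies
\begin{align}\label{weak}
\int_\R\int_{\Omega\setminus S}\big(\rho u\cdot\p_t^2\phi+\bC e(u):e(\phi)\big)\,dx\,dt=0,
\qquad \phi\in C_0^\infty(\R\times\overline\Omega).
\end{align}
Thus $\LL u=0$ off the fault, the surface $\p\Omega$ is free of traction, and the traction is continuous across the fault. If $S$ lies on a surface with unit normal $\nu$, the jump $[u]$ is the slip, and in the sense of distributions
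\[
\LL u=-\dv\big(\bC([u]\odot\nu)\,\delta_S\big),\qquad a\odot b=\tfrac12(a\otimes b+b\otimes a).
\]
This is the standard kinematic model of an earthquake \cite{AR}. Given a nonempty open set $\Sigma\subset\p\Omega$, we ask whether the seismograms $u|_{(0,T)\times\Sigma}$ determine the slip and the surface on which it occurs.

De Hoop, Oksanen and Tittelfitz \cite{dHOT} studied a scalar model of this problem with data on the whole boundary. Their source is a finite sum of impulses in time, carried by surfaces or by solid regions. They recover it when it moves subsonically and either the impulses are well separated in time, or they are translates of one profile in a simple geometry. For a source on a fault, such restrictions are unnecessary once the wave field can be continued from the receivers to the fault. In an isotropic medium this continuation is available. Rocks are anisotropic, however, and for anisotropic elasticity with smooth coefficients it has been missing.

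The difficulty is geometric. The static characteristic equation defines a real sextic curve in $\C P^2$ with no real points. If the curve is nonsingular, Klein's formula \cite{Klein} gives it twelve real bitangents, counted with multiplicity, each touching at a conjugate pair of points. Each bitangent produces a great circle of normal directions with a double complex characteristic root. So double roots cannot be removed by perturbing the medium. For scalar elliptic equations, roots of this kind can destroy unique continuation \cite{Plis}.

Our starting point is that a wave starting from rest has a moving front. We show that uniqueness across such a front needs simple characteristics only along \emph{one} ray in the half-plane of complex time frequencies, and that the ray may be chosen freely. If every ray fails, then there is a curve of complex characteristics whose group velocities are real. For slowly moving fronts this contradicts the fact that the equation is even in the frequency. Hence a front cannot move arbitrarily slowly, and the wave must reach the receivers.

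\subsection{Previous literature}

Unique continuation across non-characteristic surfaces for the scalar wave equation with time-independent coefficients is due to Tataru \cite{T1}; see \cite{Hor97,RZ,T2} for more general operators. These theorems impose their hypotheses where the real part of the time frequency is zero. Logarithmic stability was proved in \cite{BKL,LLe}, with the optimal rate in \cite{LLe}. Eller, Isakov, Nakamura and Tataru \cite{EINT} treated isotropic elasticity. De Hoop, Lassas, Lu and Oksanen \cite{dHLLO} quantified that result and used it to recover the slip on a known fault in an isotropic medium.

For anisotropic elasticity, Holmgren's theorem covers analytic coefficients. There are also results for the static system in the plane \cite{NW} and for isotropic media with residual stress \cite{UW}. We know of no published theorem giving continuation from an arbitrary open set for an open class of smooth, fully anisotropic media in three dimensions.

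The recovery of a fault from static displacements in isotropic media is studied in \cite{ABMdH,ABM}. From there we take the assumption that the faults are graphs, and the idea of considering the region enclosed between two faults. For a recent result on a moving point source in an acoustic medium, see \cite{QXZ}.

Several of our tools are borrowed. The Gaussian weight in the frequency variable is Tataru's device. Lemma \ref{lem_treves} is a variable coefficient version of an identity of Tr\`eves \cite{Tr} and Newman and Shapiro \cite{NS}. The use of a large parameter to treat a product of two operators goes back to H\"ormander \cite{Hor59}, and the multiplier in Lemma \ref{lem_lowpass} is of the kind used in \cite{LLe}.

\section{Statement of the results}

The acoustic tensor is $\Gamma(x,\xi)_{ik}=\sum_{j,l}\bC_{ijkl}(x)\xi_j\xi_l$. We set
\[
p(x,\omega,\xi)=\det\big(\Gamma(x,\xi)-\rho(x)\omega^2I\big),\qquad q(x,\xi)=\det\Gamma(x,\xi),
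\]
and omit $x$ when it is fixed. The products $a\cdot b$ and $A:B$ are bilinear, also for complex arguments. Note that $q(\xi)>0$ for real $\xi\ne0$.

We use two alternative conditions. The first concerns a single stiffness tensor:
\begin{align}\tag{ND}\label{ND}
\begin{split}
&\text{if $\zeta\in\C^3\setminus0$ and $q(\zeta)=\overline\zeta\cdot\nabla q(\zeta)=0$, then $\nabla q(\zeta)\ne0$}\\
&\text{and $0$ is an algebraically simple eigenvalue of $\Gamma(\zeta)$.}
\end{split}
\end{align}
In other words, the sextic $q=0$ is nonsingular, and $\tr\adj\Gamma\ne0$ where its real bitangents touch it. Here $\adj$ denotes the adjugate matrix. The condition does not require the three wave speeds to be distinct in every direction, or the slowness surface to be convex.

The second condition concerns media that are transversely isotropic near a point $x_0$, with a smooth unit axis $a(x)$ and smooth moduli $c_{ij}(x)$. Write $\xi=\xi_aa+\xi_\perp$ with $a\cdot\xi_\perp=0$, and let $R=\xi_\perp\cdot\xi_\perp$. Then $p=p_1p_2$, where
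\begin{align}\label{factors}
\begin{split}
p_1&=c_{66}R+c_{44}\xi_a^2-\rho\omega^2,\\
p_2&=(c_{11}R+c_{44}\xi_a^2-\rho\omega^2)(c_{44}R+c_{33}\xi_a^2-\rho\omega^2)-(c_{13}+c_{44})^2R\xi_a^2.
\end{split}
\end{align}
For such a medium the condition at $x_0$ is
\begin{align}\tag{TI}\label{TI}
\nabla_{\omega,\xi}\,p_2\ne0\ \text{ and }\ \p_Rp_2\ne0\ \text{ at every real zero $(\omega,\xi)\ne0$ of $p_2$.}
\end{align}
It holds for isotropic moduli, and therefore whenever the transverse isotropy is weak.

\begin{definition}
A point is \emph{regular} if \eqref{ND} holds there, or if the medium is transversely isotropic near it and \eqref{TI} holds there. The medium is \emph{admissible} if the set of non-regular points has zero two-dimensional Hausdorff measure.
\end{definition}

By homogeneity and compactness both conditions are open, so the regular points form an open set. The following theorem, proved in Section \ref{sec_size}, shows that admissibility is a mild requirement. Concrete examples are given in Section \ref{sec_examples}.

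\begin{theorem}\label{th_size}
In the $21$-dimensional cone of stiffness tensors, those violating \eqref{ND} form a relatively closed semialgebraic set of dimension at most $19$. The admissible media contain an open and dense set in the Whitney $C^\infty$ topology. Moreover, for every smooth medium $(\rho,\bC)$ and almost every constant stiffness tensor $\bC_0$, the medium $(\rho,\bC+\bC_0)$ is admissible.
\end{theorem}

We turn to unique continuation. The next three results are proved in Section \ref{sec_uc}. For a connected open set $X$, let $d_X$ be the distance defined by the Euclidean lengths of paths in $X$.

\begin{theorem}\label{th_stab}
Let $Y$ be a compact set of regular points. There is $L>0$ with the following property. Let $X\subset Y$ be open and connected, let $O\subset X$ be open and nonempty, let $K\subset X$ be compact, and let $T>T'>0$ satisfy
\[
T-T'>L\max_{x\in K}d_X(x,O).
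\]
Then there is $C>0$ such that if $\LL u=0$ in $(-\infty,T)\times X$, $u=0$ for $t<0$, and
\[
\|\p_tu\|_{L^2((-\infty,T)\times X)}\le1,\qquad \|u\|_{L^2((0,T)\times O)}\le\eps,
\]
where $0<\eps\le1/2$, then
\[
\|u\|_{L^2((0,T')\times K)}\le\frac{C}{|\log\eps|}.
\]
If all points of $Y$ are of type \eqref{TI}, one may take $L$ to be the reciprocal of the smallest phase speed on $Y$.
\end{theorem}

The modulus of continuity is the one that is optimal for the scalar wave equation \cite{LLe}.

\begin{corollary}\label{cor_uc}
Suppose that the medium is admissible, and let $X\subset\R^3$ be open and connected. Let $u\in L^2_{loc}(\R\times X)$ solve $\LL u=0$ and vanish for $t<0$. If $u=0$ on $\R\times O$ for a nonempty open set $O\subset X$, then $u=0$.
\end{corollary}

There is also a local statement, which extends Tataru's theorem to moving fronts in anisotropic media.

\begin{theorem}\label{th_local}
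For each regular point $x_0$ there is a finite set $\mathcal E\subset\R^3$, empty in the case \eqref{TI}, with the following property. Let $\psi$ be a real $C^2$ function such that $\eta=\nabla\psi(x_0)$ satisfies $p(x_0,1,\eta)\ne0$ and $\eta\notin\mathcal E$. If an $L^2$ solution of $\LL u=0$ near $(\psi(x_0),x_0)$ vanishes for $t<\psi(x)$, then it vanishes near that point.
\end{theorem}

Finally, we state the result on ruptures, which is proved in Section \ref{sec_fault}. We compare two faults that satisfy one of the conditions
\begin{align}
\tag{F1}\label{F1}&\text{$S_j\subset\{x_3=f_j(x_1,x_2)\}$ for some $f_j\in C^2(\R^2)$, $j=1,2$;}\\
\tag{F2}\label{F2}&\text{$\Omega\setminus(S_1\cup S_2)$ is connected.}
\end{align}
The Cartesian frame in \eqref{F1} is arbitrary but common to both faults, and the faults may intersect in any way. Condition \eqref{F2} includes a known network $S_1=S_2$ of branching faults that encloses no volume.

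\begin{theorem}\label{th_rupture}
Suppose that the medium is admissible, and let $(S_1,u_1)$ and $(S_2,u_2)$ be ruptures satisfying \eqref{F1} or \eqref{F2}. If $u_1=u_2$ on $(0,\infty)\times\Sigma$, then $u_1=u_2$ almost everywhere.

If every point of $\overline\Omega$ is regular, there is $T_0$, depending only on $\Omega$ and the medium, such that under \eqref{F1} the equality $u_1=u_2$ on $(0,T)\times\Sigma$ implies $u_1=u_2$ for $t<T-T_0$.
\end{theorem}

Under \eqref{F1} the singular part of $\nabla u_j$ is $[u_j]\otimes\nu\,\delta_{S_j}$. The data therefore determine the part of the fault that slips, together with the whole slip history. The rupture may be subsonic or supershear, and it may nucleate at several places.

Let us indicate the limits of these results. They do not cover every smooth medium. For example, an isotropic region that merges smoothly into a general anisotropic one may be bounded by a surface of non-regular points. We make no global claim for waves that do not start from rest, and in the case \eqref{ND} we do not claim the optimal value of $L$.

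\section{Complex characteristics}

At a regular point we have a smooth local factorization $p=p_1p_2$. It is \eqref{factors} in the case \eqref{TI}, and we take $p_1=1$, $p_2=p$ in the case \eqref{ND}. For $\eta\in\R^3$ we write $N=(-1,\eta)$. In this section $\nabla p$ is the gradient in $(\omega,\xi)$.

\begin{definition}\label{def_simple}
A slowness $\eta\in\R^3$ is \emph{simple} at a regular point if there is $\kappa\in\R$ such that, for each of $f=p_1$ and $f=p_2$, the equations
\begin{align}\label{double}
f(\zeta)=N\cdot\nabla f(\zeta)=0,\qquad \zeta=(\kappa,\xi)+iN,
\end{align}
have no solution $\xi\in\R^3$.
\end{definition}

The classical hypothesis corresponds to $\kappa=0$. We will use standard facts about semialgebraic sets, namely selection, analytic stratification and the dimension of fibres; see \cite{BCR}.

\subsection{Real tangent planes}

\begin{lemma}\label{lem_real}
Let $f$ be a homogeneous polynomial on $\C^4$ with $f(N)\ne0$. Let $\xi(\kappa)$ be a semialgebraic solution of \eqref{double} for $\kappa$ in an interval, and write $\Xi(\kappa)=(\kappa,\xi(\kappa))$ and $\zeta(\kappa)=\Xi(\kappa)+iN$. Then $\kappa\mapsto[\zeta(\kappa)]\in\C P^3$ is finite-to-one and takes non-real values. On an open dense set of $\kappa$, the function $\Xi$ is analytic, the vectors $\Xi,\Xi',N$ are linearly independent, and $\nabla f(\zeta(\kappa))$ annihilates them. For these $\kappa$, the vector $\nabla f(\zeta(\kappa))$ is a complex multiple of a real vector.
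\end{lemma}

\begin{proof}
As $f(N)\ne0$, the vector $\Xi$ is not parallel to $N$. Hence $[\zeta]$ is non-real, and it determines the real plane $\Pi(\kappa)=\operatorname{span}(\Xi,N)$.

A fixed plane $\operatorname{span}(\Xi_0,N)$ occurs for at most $\deg f$ values of $\kappa$. Indeed, if $\Xi=a\Xi_0+bN$, then $(b+i)/a$ is a root of the nonzero polynomial $z\mapsto f(\Xi_0+zN)$, and this root determines $a$ and $b$. This proves the first claim. It also shows that $\Pi$ is not constant on any interval. Since $\Xi$ is analytic outside a finite set, $\Xi'\notin\Pi$ on an open dense set.

Finally, $N\cdot\nabla f=0$ by \eqref{double}, so $\Xi\cdot\nabla f=0$ by Euler's identity. Differentiating $f(\zeta(\kappa))=0$ gives $\Xi'\cdot\nabla f=0$.
\end{proof}

The next lemma is the reason why a front cannot stall.

\begin{lemma}\label{lem_bounded}
If \eqref{ND} holds at $x_0$, there is $L$ such that every $\eta$ with $|\eta|>L$ is simple at every point near $x_0$.
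\end{lemma}

\begin{proof}
Suppose that $x_n\to x_0$, $|\eta_n|\to\infty$, and $\eta_n$ is not simple at $x_n$. We may assume that $\eta_n/|\eta_n|\to\eta_*$. By ellipticity, $p(x_n,-1,\eta_n)\ne0$ for large $n$. With $q=q(x_0,\cdot)$, consider the set
\[
\mathcal F=\{\zeta\in\R^3+i\eta_*:\ q(\zeta)=\eta_*\cdot\nabla q(\zeta)=0\}.
\]
The sextic $q=0$ is nonsingular, hence irreducible, and $\eta_*\cdot\nabla q$ is a nonzero quintic. By B\'ezout's theorem they have finitely many common zeros in $\C P^2$. These are non-real, so each has at most one representative with imaginary part $\eta_*$. Thus $\mathcal F$ is finite.

By Euler's identity, $\overline\zeta\cdot\nabla q(\zeta)=0$ on $\mathcal F$. Put $H=\tr\adj(\Gamma-\rho\omega^2I)$. Then \eqref{ND} gives
\[
Z(\zeta):=H(x_0,0,\zeta)\,\overline{\nabla q(\zeta)}\ne0,\qquad\zeta\in\mathcal F.
\]
For each $\zeta\in\mathcal F$, the vector $(\kappa-i)Z(\zeta)$ is real for at most one $\kappa\in\R$. Fix a value of $\kappa$ for which none of these vectors is real.

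By Lemma \ref{lem_real} there are $\kappa_n\to\kappa$ and solutions $(\kappa_n-i,\zeta_n)$ of \eqref{double} for $f=p(x_n,\cdot)$, with $\Im\zeta_n=\eta_n$, at which $\nabla p$ is a complex multiple of a real vector. Since $\p_\omega p=-2\rho\omega H$, we have
\begin{align}\label{realvec}
(\kappa_n-i)\,\big(H\,\overline{\nabla_\xi p}\big)(x_n,\kappa_n-i,\zeta_n)\in\R^3.
\end{align}
Along a subsequence, $(\kappa_n-i,\zeta_n)/|\zeta_n|\to(0,\zeta)$ with $|\zeta|=1$, and \eqref{double} gives $q(\zeta)=\eta_*\cdot\nabla q(\zeta)=0$. By ellipticity $\Im\zeta\ne0$, so a positive multiple of $\zeta$ belongs to $\mathcal F$. Dividing \eqref{realvec} by $|\zeta_n|^9$ and passing to the limit, we find that $(\kappa-i)Z(\zeta)$ is real. This contradicts the choice of $\kappa$.
\end{proof}

\begin{lemma}\label{lem_finite}
At a point where \eqref{ND} holds, all but finitely many $\eta$ with $p(N)\ne0$ are simple.
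\end{lemma}

\begin{proof}
At a zero of $p$ with $\omega=0$ we have $\nabla p=(0,\nabla q)\ne0$. Every algebraic curve in $\C P^3$ meets the plane $\omega=0$, so the surface $p=0$ has finitely many singular points.

We claim that no real plane $\nu\cdot\zeta=0$ is tangent to the surface at infinitely many points. Otherwise the equations $p=\nu\cdot\zeta=0$, $\nabla p\in\C\nu$ hold on an algebraic curve. At a point of this curve with $\omega=0$ we see that the $\omega$-component of $\nu$ is zero. Thus $\p_\omega p=0$ on the curve, and the plane contains the point $(1,0)$, which is not on the surface. Each real line through this point within the plane meets the curve at some $(\omega,\xi)$ with $\xi\in\R^3\setminus0$. There $\omega\ne0$, and $\rho\omega^2$ is a multiple eigenvalue of the real symmetric matrix $\Gamma(\xi)$. Hence $\adj(\Gamma-\rho\omega^2I)=0$ and $\nabla p=0$. This gives infinitely many singular points, and the claim follows.

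Let $G\subset\R P^3$ be the semialgebraic set of real planes tangent to the surface at a non-real smooth point. Then $\dim G\le1$. For otherwise there is a smooth two-parameter family of such planes $\nu$, with points of tangency $\zeta$, such that $\nu,\p_1\nu,\p_2\nu$ are independent. As $\nu\cdot\zeta=\nu\cdot\p_j\zeta=0$, these three real vectors annihilate $\zeta$, so that $[\zeta]$ is real. Thus $G$ is a finite union of points and connected analytic arcs.

Suppose now that $p(N)\ne0$ and $\eta$ is not simple. Lemma \ref{lem_real} gives, on some interval, an analytic semialgebraic curve $\nu(\kappa)$ in $\R^4$ that annihilates $\Xi,\Xi',N$ and satisfies $[\nu(\kappa)]\in G$. By the claim, $\nu$ and $\nu'$ are independent on a dense open set. Both annihilate $\Pi(\kappa)$, which is not constant on any interval. Hence the values of $\nu$ on any subinterval span the three-dimensional space $N^\perp$. Some subinterval is mapped into one of the arcs of $G$. By analyticity this whole arc lies in $N^\perp$, and so it determines $N$. There are finitely many arcs.
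\end{proof}

\begin{lemma}\label{lem_TI}
At a point of type \eqref{TI}, every $\eta$ with $p(N)\ne0$ is simple.
\end{lemma}

\begin{proof}
Let $f$ be $p_1$ or $p_2$. We show that \eqref{double} has no solution for large $\kappa$. The set of $\kappa$ for which it has one is semialgebraic, so in the contrary case there is a semialgebraic solution $\xi(\kappa)$ for all large $\kappa$. As $\kappa\to\infty$, the point $\zeta(\kappa)/|\Xi(\kappa)|$ approaches the set of real unit zeros of $f$. Therefore $\nabla f$ and $\p_Rf$ are nonzero at $\zeta(\kappa)$ for large $\kappa$. For $p_2$ this follows from \eqref{TI}, and for $p_1$ it is clear.

Choose a unit vector $b\perp a$ with $\eta_\perp\in\R b$. We may assume that $\xi_\perp(\kappa)\in\R b$. Indeed, if $\eta_\perp=0$, this is achieved by a rotation about the axis. If $\eta_\perp\ne0$, it holds on the set in Lemma \ref{lem_real}, because $\nabla_\perp f=2(\p_Rf)(\xi_\perp+i\eta_\perp)$ is a complex multiple of a real vector.

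Now the independent vectors $\Xi,\Xi',N$ span $V=\R\times\operatorname{span}(a,b)$. The vector $\nabla f(\zeta)$ lies in the complexification of $V$ and annihilates $V$. So it is zero, a contradiction.
\end{proof}

\subsection{The size of the degenerate set}\label{sec_size}

\begin{proof}[Proof of Theorem \ref{th_size}]
The set $\mathcal D$ of tensors violating \eqref{ND} is semialgebraic by the Tarski--Seidenberg theorem, and relatively closed because we may take $|\zeta|=1$.

Let $E$ be a complex symmetric matrix that is not a multiple of a real one. As $\bC$ runs over all real symmetric maps, $\bC E$ runs over the real hyperplane
\[
\mathcal H_E=\{\sigma:\ \sigma:\overline E\in\R\}
\]
in the space of complex symmetric matrices. Let $W$ be a complex subspace of complex codimension $m$, and suppose that $\sigma=\bC E\in W$ for some positive definite $\bC$. Then $i\sigma\in W\setminus\mathcal H_E$, so $W+\mathcal H_E$ is the whole space. Hence the condition $\bC E\in W$ has real codimension $2m$.

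Let $\zeta$ violate \eqref{ND}. Suppose first that $\Gamma(\zeta)$ has rank two, with kernel $\C v$. Then $\adj\Gamma(\zeta)=c\,v\otimes v$ with $c\ne0$. Put $E=\zeta\odot v$ and $\sigma=\bC E$. We have
\[
\sigma\zeta=\Gamma(\zeta)v=0,\qquad\nabla q(\zeta)=2c\,\sigma v,\qquad\tr\adj\Gamma(\zeta)=c\,v\cdot v.
\]
As $\sigma:E=0$, the matrix $E$ is not a multiple of a real one. There are three possibilities.
\begin{center}
\begin{tabular}{lclc}
$([\zeta],[v])$ & real parameters & conditions on $\sigma$ & real codimension\\ \hline
$v\parallel\zeta$ & 4 & $\sigma\zeta=0$ & 6\\
$v\nparallel\zeta$ & 8 & $\sigma\zeta=0$, $\sigma v=0$ & 10\\
$v\nparallel\zeta$, $v\cdot v=0$ & 6 & $\sigma\zeta=0$, $\overline\zeta\cdot\sigma v=0$ & 8
\end{tabular}
\end{center}
In the last line the four complex conditions are independent, since $v$ and $\overline\zeta$ are nonzero modulo $\zeta$. Each line contributes a set of dimension at most $19$.

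Suppose next that $\Gamma(\zeta)$ has rank at most one. We have $\Gamma(\zeta)=\widetilde\bC(\zeta\otimes\zeta)$, where $\widetilde\bC_{ikjl}=\frac12(\bC_{ijkl}+\bC_{ilkj})$. The map $\bC\mapsto\widetilde\bC$ is a linear bijection on the real symmetric maps, since $\bC_{ijkl}=\widetilde\bC_{ikjl}+\widetilde\bC_{iljk}-\widetilde\bC_{ijkl}$. For fixed non-real $[\zeta]$, the linear map $\bC\mapsto\Gamma(\zeta)$ is therefore onto the $11$-dimensional space $\mathcal H_{\zeta\otimes\zeta}$. The matrices $b\otimes b$ in this space are those with $(b\cdot\overline\zeta)^2\in\R$, and they form a set of dimension $5$. So we have codimension $6$ against $4$ parameters, and $\dim\mathcal D\le19$.

Take a Whitney stratification of $\mathcal D$. If $x\mapsto\bC(x)$ is transversal to the strata, then $\bC^{-1}(\mathcal D)$ is a union of finitely many submanifolds of dimension at most one, and the medium is admissible. The maps transversal to a closed Whitney stratified set form an open and dense set \cite[Part I, \S1.3]{GM}. The last claim follows from the parametric transversality theorem.
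\end{proof}

\section{Unique continuation}\label{sec_uc}

We write $\hat v(z)=\int e^{-izt}v(t)\,dt$ and $\LL(z)=-\dv\bC e(\cdot)-\rho z^2$.

\subsection{An estimate near one complex frequency}

Let $0<h\le k\le1$ and let $B\subset\R^3$ be a ball. For polynomials $V(w)$ in $w\in\C$ with coefficients in $C_0^\infty(B;\C^3)$, we use the norms
\[
\|f\|_m^2=\sum_{|\alpha|\le m}\|(hD)^\alpha f\|_{L^2}^2,\qquad
[V]_m^2=\int_\C\|V(w)\|_m^2\,d\gamma,\qquad d\gamma=\frac{e^{-|w|^2/k}}{\pi k}\,dA(w).
\]
Here $D=-i\p_x$ and $dA$ is the area measure.

\begin{lemma}\label{lem_treves}
Let $P(w)=\sum_{j=0}^mw^jA_j$, where $A_j=\sum_{|\alpha|\le m}a_{j\alpha}(x)(hD)^\alpha$ has smooth scalar coefficients, and let $P'=\p_wP$. Then, with $C$ independent of $h$, $k$ and $V$,
\[
k[P'V]_0^2\le m[PV]_0^2+ChJ,\qquad J=\sum_{j=0}^m[w^jV]_m^2.
\]
\end{lemma}

\begin{proof}
As the coefficients are scalar, $|([A_l^*,A_j]f,g)_{L^2}|\le Ch\|f\|_m\|g\|_m$. Denoting the inner product of $[\cdot]_0$ by angle brackets, we obtain
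\[
[PV]_0^2=\sum_{j,l}\langle w^jA_l^*V,w^lA_j^*V\rangle+O(hJ).
\]
On polynomials in $L^2(\gamma)$, the adjoint of multiplication by $w$ is $k\p_w$. By Leibniz's rule,
\[
(k\p_w)^lw^j=\sum_n\frac{k^n}{n!}\,\frac{j!}{(j-n)!}\,\frac{l!}{(l-n)!}\,w^{j-n}(k\p_w)^{l-n}.
\]
Hence, with $W_n=\sum_{j\ge n}\frac{j!}{(j-n)!}(k\p_w)^{j-n}A_j^*V$,
\[
[PV]_0^2=\sum_{n=0}^m\frac{k^n}{n!}[W_n]_0^2+O(hJ).
\]
The same formula holds for $P'$ with $W_{n+1}$ in place of $W_n$. Therefore
\[
k[P'V]_0^2=\sum_{n=1}^mn\,\frac{k^n}{n!}[W_n]_0^2+O(hJ),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem_est}
Let $x_0$ be regular, and let $\psi$ be a smooth real function such that $\nabla\psi(x_0)$ is simple at $x_0$. Take $\kappa$ as in Definition \ref{def_simple}, and set
\[
z_0=\kappa-i,\qquad\Delta=\{|z-z_0|\le1/2\},\qquad\LL_h(z)=e^{iz\psi/h}\LL(z/h)e^{-iz\psi/h}.
\]
There are $c,h_0>0$ and a ball $B$ centred at $x_0$ such that
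\begin{align}\label{est}
\|U(z_0)\|_{L^2}\le\sup_{z\in\Delta}\|\LL_h(z)U(z)\|_{H^4}+e^{-c/h}\sup_{z\in\Delta}\|U(z)\|_{H^6}
\end{align}
for $0<h<h_0$ and all $U$ holomorphic near $\Delta$ with values in $H_0^6(B)$.
\end{lemma}

\begin{proof}
Write $z=z_0+w$. Let $m_j=\deg p_j$, and let $P_j(w)$ be the semiclassical differential operator with symbol
\[
a_j(x,w,\xi)=p_j(x,z,\xi-z\nabla\psi(x)).
\]
At $x=x_0$, $w=0$, the argument of $p_j$ is $(\kappa,\xi-\kappa\eta)+iN$ with $\eta=\nabla\psi(x_0)$, and $\p_wa_j=-N\cdot\nabla p_j$. Also, $p_j(x_0,0,\xi)\ne0$ for real $\xi\ne0$. As $\eta$ is simple, there are $c_0>0$ and $r\in(0,1/4)$ such that
\[
|a_j|^2+|\p_wa_j|^2\ge c_0(1+|\xi|^2)^{m_j},\qquad|x-x_0|\le2r,\quad|w|\le r,\quad\xi\in\R^3.
\]
Let $B=B_r(x_0)$. For small $h$, the semiclassical G\aa rding inequality gives
\begin{align}\label{garding}
\|f\|_{m_j}^2\le C\|P_j(w)f\|_0^2+C\|P_j'(w)f\|_0^2,\qquad f\in C_0^\infty(B),\quad|w|\le r.
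\end{align}

We take $k=\beta h$ with $\beta$ large and $h\le1/\beta$. Until $\beta$ is fixed, the constants do not depend on it. Integrate \eqref{garding} over $|w|\le r$, multiply by $k$, and use Lemma \ref{lem_treves}. The error $Ch[V]_{m_j}^2$ is absorbed when $\beta$ is large, and we get
\begin{align}\label{one}
k[V]_{m_j}^2\le C[P_jV]_0^2+C\int_{|w|>r}(1+|w|)^{12}\|V\|_{m_j}^2\,d\gamma.
\end{align}
Put $\mathcal T=\int_{|w|>r}(1+|w|)^{24}\|V\|_6^2\,d\gamma$. We apply \eqref{one} with $j=2$ to $(hD)^\alpha V$ for $|\alpha|\le m_1$, and with $j=1$ to $P_2V$. This gives
\[
k[V]_6^2\le C[P_2V]_{m_1}^2+Ch^2[V]_6^2+C\mathcal T,\qquad
k[P_2V]_{m_1}^2\le C[P_1P_2V]_0^2+C\mathcal T.
\]
The semiclassical principal symbol of $h^2\LL_h(z)$ is $\Gamma(x,\xi-z\nabla\psi)-\rho z^2I$. Let $Q$ be the fourth order operator whose symbol is the adjugate of this matrix. Then
\[
\mathcal P:=Qh^2\LL_h=P_1P_2I+h\mathcal R,
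\]
where $\mathcal R$ is a matrix polynomial of degree at most five in $(w,hD)$, with uniformly bounded coefficients. Consequently
\[
k^2[V]_6^2\le C[\mathcal PV]_0^2+Ch^2[V]_6^2+C\mathcal T.
\]
We fix $\beta$ so large that the middle term is absorbed. Since $V(0)=\int V\,d\gamma$,
\begin{align}\label{two}
k\|V(0)\|_0\le C[\mathcal PV]_0+C\mathcal T^{1/2}.
\end{align}
By density this holds for polynomials with coefficients in $H_0^6(B)$.

Let $M=\sup_\Delta\|U\|_6$, and let $V$ be the Taylor polynomial of $U(z_0+w)$ of degree $d=\lfloor1/(16k)\rfloor$. Cauchy's estimates give $\|U(z_0+w)-V(w)\|_6\le2^{-d}M$ for $|w|\le r$. For all $w$ they give
\[
\|V(w)\|_6\le(d+1)M\max(1,2|w|)^d\le(d+1)Me^{|w|^2/(4k)}.
\]
Thus $2^{-d}M+\mathcal T^{1/2}\le Me^{-2c/h}$ for some $c>0$ and small $h$, and
\[
[\mathcal PV]_0\le Ch^2\sup_\Delta\|\LL_hU\|_{H^4}+CMe^{-2c/h}.
\]
Now \eqref{est} follows from \eqref{two}.
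\end{proof}

\subsection{The arrival function}

To obtain uniqueness and stability together, we define an arrival time for a sequence of solutions. Let $X$ be a bounded open set of regular points, let $0<T_1<T$, and let $\mu_n\to\infty$. Suppose that
\begin{align}\label{seq}
\LL u_n=0\ \text{ in }(-\infty,T)\times X,\qquad u_n=0\ \text{ for }t<0,\qquad\|\p_tu_n\|_{L^2}\le1.
\end{align}
Let $\p_t^{-1}$ denote integration from $-\infty$. Choose a smooth function $\chi(t)$ equal to $1$ for $t\le T_1$ and to $0$ near $[T,\infty)$, and put $v_n=\chi\,\p_t^{-6}u_n$.

We have $\dv\bC e(\p_t^{-j-2}u_n)=\rho\,\p_t^{-j}u_n$. By elliptic regularity, $\p_t^{-6}u_n$ is therefore bounded in $L^2(0,T;H^6(B))$ for each ball $B\Subset X$. Moreover,
\[
\LL v_n=\rho\big(2\p_t(\chi'\p_t^{-6}u_n)-\chi''\p_t^{-6}u_n\big)
\]
is supported in $t\ge T_1$. So $\hat v_n$ is entire with values in $H^6(B)$, and for $\Im z\le0$
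\begin{align}\label{bounds}
\|\hat v_n(z)\|_{L^2(X)}\le C,\qquad\|\LL(z)\hat v_n(z)\|_{H^4(B)}\le C_B(1+|z|)e^{T_1\Im z}.
\end{align}
The functions
\[
G_n^B(z)=\mu_n^{-1}\log\|\hat v_n(\mu_nz)\|_{L^2(B)}
\]
are subharmonic, or identically $-\infty$. Write $\mathbb D_r=\{|z|<r,\ \Im z<0\}$.

\begin{definition}
For $x\in X$, let $\tau(x)$ be the supremum of those $\theta\le T_1$ for which there are an open ball $B\Subset X$ containing $x$ and $r>0$ such that
\begin{align}\label{arrival}
\limsup_{n\to\infty}G_n^B(z)\le\theta\Im z,\qquad z\in\mathbb D_r.
\end{align}
\end{definition}

The function $\tau$ is lower semicontinuous, and $0\le\tau\le T_1$. By Hartogs' lemma, \eqref{arrival} holds uniformly on compact subsets of $\mathbb D_r$. By \eqref{bounds} and interior elliptic estimates, whose constants grow polynomially in the frequency, it then holds also for the $H^6$ norm on smaller balls.

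\begin{lemma}\label{lem_ray}
Let $\theta>0$, $s_0>0$ and $z_0=\kappa-i$. Suppose that $\limsup G_n^B(sz_0)\le-\theta s$ for $0<s<s_0$. Then for each $\theta'<\theta$ there is $r>0$ such that \eqref{arrival} holds with $\theta'$.
\end{lemma}

\begin{proof}
Let $r_0=s_0|z_0|$. The ray through $z_0$ divides $\mathbb D_{r_0}$ into two sectors. Consider one of them, of opening $\alpha<\pi$. The subharmonic functions $G_n^B-\theta\Im z$ are at most $\theta r_0+o(1)$ on its closure, and their upper limit is at most $0$ on its straight sides. By Fatou's lemma, their upper limit at an interior point $z$ is at most $\theta r_0$ times the harmonic measure of the circular arc.

Let $\vartheta\in(0,\alpha)$ be the angle between $z$ and the real side of the sector. Mapping the sector to a half-disc shows that, for small $|z|$, this harmonic measure is at most
\[
C|z|^{\pi/\alpha}\sin(\pi\vartheta/\alpha)\le C'|z|^{\pi/\alpha-1}|\Im z|.
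\]
As $\pi/\alpha>1$, the claim follows.
\end{proof}

\begin{lemma}\label{lem_touch}
Let $\psi\in C^2$ satisfy $\psi\le\tau$ near $x_0\in X$ and $\psi(x_0)=\tau(x_0)<T_1$. Then $\nabla\psi(x_0)$ is not simple at $x_0$.
\end{lemma}

\begin{proof}
Suppose that it is simple. We replace $\psi$ by a quadratic polynomial with the same value and gradient at $x_0$, such that $\tau\ge\psi+|x-x_0|^2$ near $x_0$. Choose $B=B_b(x_0)\Subset X$ so small that this inequality and $\psi\le T_1-b^2$ hold on $\overline B$, and that \eqref{est} holds on $B$. Let $c$ be the constant in \eqref{est}, and put $\eps=\min(c/4,b^2/8)$.

Each $x\in\overline B$ has a neighbourhood on which $\psi\le\psi(x)+\eps/2$ and \eqref{arrival} holds with $\theta=\tau(x)-\eps/2$. By compactness there is $r>0$ such that, locally uniformly for $z\in\mathbb D_r$,
\[
\limsup_{n\to\infty}\mu_n^{-1}\log\|e^{i\mu_nz\psi}\hat v_n(\mu_nz)\|_{H^6(A)}\le
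\begin{cases}
\eps|\Im z|,&A=B,\\
-b^2|\Im z|/8,&A=B\setminus\overline{B_{b/2}(x_0)}.
\end{cases}
\]
Choose $\phi\in C_0^\infty(B)$ equal to $1$ on $B_{b/2}(x_0)$. For any $s>0$ with $s\Delta\subset\mathbb D_r$, set
\[
h=\frac1{s\mu_n},\qquad U(z)=\phi\,e^{iz\psi/h}\hat v_n(z/h).
\]
On $\Delta$ we have $1/2\le|\Im z|\le3/2$, so $\|U\|_{H^6}\le e^{2\eps/h}$ for large $n$. Furthermore,
\[
\LL_hU=e^{iz\psi/h}\big(\phi\,\LL(z/h)+[\LL(z/h),\phi]\big)\hat v_n(z/h).
\]
We estimate the first term by \eqref{bounds} and the second by the bound on the shell. This gives $\|\LL_hU\|_{H^4}\le e^{-b^2/(17h)}$ for large $n$. By \eqref{est} there is $\delta>0$, independent of $s$, such that $\|U(z_0)\|_{L^2}\le e^{-2\delta/h}$ for large $n$.

Let $B_0\subset B_{b/2}(x_0)$ be a ball about $x_0$ on which $\psi\ge\tau(x_0)-\delta$. We have shown that
\[
\limsup_{n\to\infty}G_n^{B_0}(sz_0)\le-(\tau(x_0)+\delta)s
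\]
for all small $s>0$. By Lemma \ref{lem_ray}, this contradicts the definition of $\tau(x_0)$.
\end{proof}

\begin{lemma}\label{lem_lowpass}
If $0<\theta<\tau(x_0)$, there is a ball $B\ni x_0$ such that $\|u_n\|_{L^2((0,\theta)\times B)}=O(1/\mu_n)$.
\end{lemma}

\begin{proof}
Choose $\theta'>\theta$, $B$ and $r$ such that \eqref{arrival} holds with $\theta'$. The functions $f_n=\p_t^6v_n$ are bounded in $H^1(\R;L^2(B))$ and equal $u_n$ for $t<T_1$. Write $\mu=\mu_n$ and
\[
m(z)=(\pi\mu)^{-1/2}\int_{-r\mu/4}^{r\mu/4}e^{-(z-s)^2/\mu}\,ds.
\]
On the real axis $0\le m\le1$, and $1-m$ is exponentially small in $\mu$ for $|z|\le r\mu/8$. By Plancherel's theorem, $\|f_n-m(D_t)f_n\|_{L^2(\R\times B)}=O(1/\mu)$.

For $y>0$, a shift of contour gives
\[
m(D_t)f_n(t)=\frac1{2\pi}\int_{\Im z=-y\mu}e^{izt}m(z)(iz)^6\hat v_n(z)\,dz.
\]
On this line $|m|\le C\mu^{1/2}e^{(y^2-d^2)\mu}$, where $d$ is the distance from $\Re z/\mu$ to $[-r/4,r/4]$. Let $0<t<\theta$ and $y<r/2$. Up to polynomial factors, the $L^2(B)$ norm of the integrand is at most
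\[
e^{(y^2-(\theta'-\theta)y+o(1))\mu}\ \text{ if }|\Re z|\le r\mu/2,\qquad
e^{(y^2+\theta y-d^2)\mu}\ \text{ otherwise}.
\]
In the second case $d\ge r/4$. For small fixed $y$ the integral is therefore exponentially small in $\mu$.
\end{proof}

\subsection{Local and global continuation}

We use the following criterion \cite[Ch.~1, Th.~7.3]{CLSW}. Let $\tau$ be a real-valued lower semicontinuous function on an open ball. Suppose that $|\nabla\psi(x)|\le L$ whenever $\psi\in C^2$, $\psi\le\tau$ near $x$ and $\psi(x)=\tau(x)$. Then $\tau$ is $L$-Lipschitz on the ball.

\begin{proof}[Proof of Theorem \ref{th_stab}]
We have $p(x,-1,\eta)\ne0$ when $|\eta|$ exceeds the reciprocal of the smallest phase speed at $x$. By Lemmas \ref{lem_bounded} and \ref{lem_TI} and compactness, there is $L$ such that all $\eta$ with $|\eta|>L$ are simple at all points of $Y$. In the case \eqref{TI} the stated value of $L$ has this property.

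Suppose that the estimate fails. Then there are solutions $u_n$ of \eqref{seq} and numbers $\mu_n\ge\log2$ with
\[
\|u_n\|_{L^2((0,T)\times O)}\le e^{-\mu_n},\qquad\mu_n\|u_n\|_{L^2((0,T')\times K)}\to\infty.
\]
As $u_n$ is bounded in $L^2$, we have $\mu_n\to\infty$. Choose $T_1<T$ with $T_1-T'>L\max_Kd_X(\cdot,O)$, and let $\tau$ be the arrival function. For $B\Subset O$ we have $\limsup G_n^B\le-1$ in the lower half-plane. Taking $r=1/T_1$ in \eqref{arrival} shows that $\tau=T_1$ on $O$.

Let $\psi$ touch $\tau$ from below at $x$. If $\tau(x)=T_1$, then $\psi$ has a local maximum at $x$ and $\nabla\psi(x)=0$. Otherwise $|\nabla\psi(x)|\le L$ by Lemma \ref{lem_touch}. So $\tau$ is locally $L$-Lipschitz, and
\[
\tau(x)\ge T_1-Ld_X(x,O)>T',\qquad x\in K.
\]
Covering $K$ by finitely many balls from Lemma \ref{lem_lowpass}, we get $\|u_n\|_{L^2((0,T')\times K)}=O(1/\mu_n)$. This is a contradiction.
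\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_uc}]
The set $Z$ of non-regular points is closed and has zero two-dimensional measure. Hence $X\setminus Z$ is connected and has full measure in $X$. Any of its points lies, together with a point of $O$, in a connected open set whose closure is compact in $X\setminus Z$. On that set we apply Theorem \ref{th_stab} to a multiple of $\p_t^{-1}u$ and let $\eps\to0$. Since $T$ is arbitrary, $u$ vanishes there for all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_local}]
Let $\mathcal E$ be the set of $\eta$ with $p(x_0,N)\ne0$ that are not simple at $x_0$. By Lemmas \ref{lem_finite} and \ref{lem_TI} it is finite, and empty in the case \eqref{TI}.

After a translation in time, we may assume that $t_0=\psi(x_0)>0$ and that $u$ is a solution on $(0,2t_0)\times X$, where $X$ is a small ball of regular points on which $|\psi-t_0|<t_0/2$. Extend $u$ by zero to $t\le0$. Take $T=2t_0$, $T_1=3t_0/2$ and $\mu_n=n$, and let every $u_n$ be the same nonzero multiple of $\p_t^{-1}u$, so that \eqref{seq} holds. The support condition gives $\tau\ge\psi$. Then $\tau(x_0)>t_0$ by Lemma \ref{lem_touch}, and $u=0$ near $(t_0,x_0)$ by Lemma \ref{lem_lowpass}.
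\end{proof}

\section{Recovery of the fault and the slip}\label{sec_fault}

\begin{proof}[Proof of Theorem \ref{th_rupture}]
We convolve $u_1$ and $u_2$ in time with an approximate identity supported in $t>0$. This preserves the hypotheses, so we may assume that $u_j\in C^\infty(\R;H^1(\Omega\setminus S_j))$. Put $w=u_1-u_2$, and let $T=\infty$ in the first part of the theorem.

\emph{Step 1: continuation from the receivers.} In the case \eqref{F2} let $D=S_1\cup S_2$. In the case \eqref{F1} let $D$ be the union of $S_1$, $S_2$ and all vertical segments joining a point of $S_1$ to a point of $S_2$. As $\Omega$ is convex, $D$ is a compact subset of $\Omega$.

Choose a small ball $B$ centred on $\Sigma$, with $B\cap\p\Omega\subset\Sigma$ and $B\cap D=\emptyset$. Set $X=(\Omega\setminus D)\cup B$ and $O=B\setminus\overline\Omega$, and extend $w$ by zero to $O$. For $t<T$ the trace of $w$ on $\Sigma$ vanishes, so the extension lies in $H^1(X)$. By \eqref{weak} it solves $\LL w=0$ in $(-\infty,T)\times X$. In the case \eqref{F2}, Corollary \ref{cor_uc} now finishes the proof.

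Assume \eqref{F1} from now on. Each vertical line meets $D$ in an interval, possibly empty or a single point. So any point of $\Omega\setminus D$ can be joined to $O$ within $X$, by moving vertically towards $\p\Omega$ and then along a parallel surface close to $\p\Omega$. The lengths of these paths have a bound $\ell$ depending only on $\Omega$. In particular $X$ is connected. We conclude that
\begin{align}\label{outside}
w=0\quad\text{in }(-\infty,T')\times(\Omega\setminus D).
\end{align}
Here $T'=\infty$ in the first part, by Corollary \ref{cor_uc}. In the second part we apply Theorem \ref{th_stab}, with $Y$ a fixed compact neighbourhood of $\overline\Omega$ and $B\subset Y$, and obtain $T'=T-T_0$ with $T_0=L\ell+1$.

\emph{Step 2: the region between the faults.} Fix $t<T'$ and let $\sigma=\bC e(w)\in L^2(\Omega)$, computed off the faults. By \eqref{outside}, $w$ and $\sigma$ vanish outside $D$. By \eqref{weak},
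\begin{align}\label{global}
\int_D\big(\rho\,\p_t^2w\cdot\phi+\sigma:e(\phi)\big)\,dx=0,\qquad\phi\in H^1(\R^3).
\end{align}
We show that the same identity holds with $D$ replaced by
\[
D^+=\{x\in\Omega:\ f_1(x')<x_3<f_2(x')\},\qquad x'=(x_1,x_2).
\]
Let $g=f_2-f_1$ and $0<\eps<1$. Define the locally Lipschitz function $\lambda_\eps(x')$ to be $0$ where $g\le\eps^2$, to be $1$ where $g\ge\eps$, and to be $\log(g/\eps^2)/|\log\eps|$ in between. Take a nonnegative $\chi\in C_0^\infty(\R^2)$ equal to $1$ on the projection of $\Omega$. The vertical thickness of $D$ is at most $|g|$. Hence, as $\eps\to0$,
\begin{align*}
\int_D|\nabla\lambda_\eps|^2\,dx\le\int\chi g|\nabla\lambda_\eps|^2\,dx'
&=\frac1{|\log\eps|}\int\chi\nabla g\cdot\nabla\lambda_\eps\,dx'\\
&=-\frac1{|\log\eps|}\int\lambda_\eps\dv(\chi\nabla g)\,dx'\longrightarrow0.
\end{align*}
We use $\lambda_\eps\phi$ with $\phi\in C_0^\infty(\R^3)$ in \eqref{global} and let $\eps\to0$. By density,
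\begin{align}\label{lens}
\int_{D^+}\big(\rho\,\p_t^2w\cdot\phi+\sigma:e(\phi)\big)\,dx=0,\qquad\phi\in H^1(\R^3).
\end{align}

Multiply $\p_tu_1$ and $\p_tu_2$ by a function in $C_0^\infty(\Omega)$ that equals $1$ on $D$. Extend the first product from $\{x_3>f_1\}$, and the second from $\{x_3<f_2\}$, to elements of $H^1(\R^3)$ by reflection in the graphs. The difference $\phi$ of the extensions equals $\p_tw$ on $D^+$. With this test function, \eqref{lens} reads
\[
\frac d{dt}\int_{D^+}\big(\rho|\p_tw|^2+\bC e(w):e(w)\big)\,dx=0.
\]
As $w$ starts from rest, $w=0$ on $D^+$ for $t<T'$. The same argument applies with $f_1$ and $f_2$ interchanged. The rest of $D$ lies on the two graphs and has measure zero. Thus $w=0$ almost everywhere for $t<T'$.
\end{proof}

\section{Examples}\label{sec_examples}

\begin{example}
For isotropic moduli, $p_2=(c_{11}|\xi|^2-\rho\omega^2)(c_{44}|\xi|^2-\rho\omega^2)$ with $c_{11}>c_{44}$, so \eqref{TI} holds. In general, \eqref{TI} says that the two sheets of $p_2=0$ do not touch, and that their normals are parallel to the axis only on the axis, where the curvature is nonzero. Triplications away from the axis are allowed. There is no condition on the derivatives of the axis or of the moduli, and the medium may be isotropic on any subset.
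\end{example}

\begin{example}\label{ex_cubic}
The cubic crystal with $c_{11}=c_{44}=1$ and $c_{12}=0$ satisfies \eqref{ND}.
\end{example}

\begin{proof}
Let $s_1,s_2,s_3$ be the elementary symmetric polynomials in $y_j=\zeta_j^2$. Then $\Gamma_{jj}=s_1$ and $\Gamma_{jk}=\zeta_j\zeta_k$ for $j\ne k$, so
\[
q=s_1^3-s_1s_2+2s_3,\qquad\tr\adj\Gamma=3s_1^2-s_2.
\]
Write $q_j=\p q/\p y_j$, so that $\p q/\p\zeta_j=2\zeta_jq_j$. Let $q(\zeta)=0$ with $\zeta\ne0$.

If $s_1=0$, then $s_3=0$, and we may take $y=(1,-1,0)$. Here $q_1=\tr\adj\Gamma=1$, as required. Otherwise we normalize $s_1=1$, and then
\[
q_j=2y_j^2-y_j+2+s_2.
\]
If some $y_j$ is zero, then $s_2=1$ and the other two solve $y^2-y+1=0$. For them $q_j=1+y_j\ne0$. If no $y_j$ is zero and all $q_j$ vanish, then any two distinct values among the $y_j$ have sum $1/2$. As $s_1=1$, this forces $y=(1/3,1/3,1/3)$, where $q\ne0$. Thus the sextic is nonsingular.

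It remains to consider $s_1=1$ and $q=\tr\adj\Gamma=0$, that is, $s_2=3$ and $s_3=1$. The $y_j$ are then the roots of $y^3-y^2+3y-1$, and $q_j=y_j-1+2/y_j$. There is one real root $y\in(0.35,0.37)$ and a conjugate pair of modulus $y^{-1/2}$. Therefore
\[
\tfrac12\overline\zeta\cdot\nabla q=\sum_j|y_j|q_j=(2-y+y^2)-y^{-1/2}(1-y+2y^2)>1.7-1.6>0,
\]
and \eqref{ND} imposes no requirement at these points.
\end{proof}

Condition \eqref{ND} is open, and it is invariant under rotations and multiplication by positive numbers. So we may take the crystal of Example \ref{ex_cubic} with any smoothly varying orientation, add any smooth perturbation that is small enough in the supremum norm, multiply by any positive smooth function, and choose any density. Every point of the resulting medium is regular. In all these media, a recording of finite length on an arbitrarily small patch determines a fault of the form \eqref{F1} and its slip up to any prescribed time.

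\end{document}
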